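\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[english]{babel}

\newcommand{\PS}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\BSt}{B\mathcal{S}t}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Quot}{Quot}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{defin}[lemma]{Definition}

\begin{document}

\title{The most singular point of the Hilbert scheme of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mm$ be the ideal of the origin in $\PS=k[X_1,\dots,X_n]$. Brian\c{c}on and Iarrobino conjectured in 1978 that the strongly stable ideal $\mm^e$ has the largest tangent space on the Hilbert scheme of points that contains it. We prove this conjecture for every $n$ and in every characteristic. We also show that, if $n\geq 3$, the maximum is reached only by the translates of $\mm^e$ (Corollary \ref{BI}). This follows from a bound on all the spaces $\Ext^i(M,M)$, for any $\PS$-module $M$ of finite length, in terms of its length and its number of generators (Theorem \ref{main}). Thus $\mm^e$ also has the largest obstruction space, and the analogous statements hold for Quot schemes. For an arbitrary number of points we obtain an explicit bound, which is asymptotically sharp (Corollary \ref{asym}).
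\end{abstract}

\maketitle

\section{Introduction}

Let $I$ be an ideal of finite colength $d$ in $\PS:=k[X_1,\dots,X_n]$. The Zariski tangent space at $I$ to the Hilbert scheme $\Hilb^d(\Af^n)$ is $T(I)=\Hom_\PS(I,\PS/I)$. In this paper we study how large it can be.

The question comes up as soon as one writes local equations for the Hilbert scheme. Roggero \cite{Ro} associates to every strongly stable ideal $J$ an explicit affine scheme $\BSt(J)$, its \emph{stratum}. In characteristic $0$, suitable strata and their translates give an open cover of the Hilbert scheme (see \cite{CR}, \cite{BLR}). The dimension of the tangent space at the origin is the least number of parameters needed to describe a stratum near $J$. By semicontinuity, the largest tangent space of the whole Hilbert scheme occurs at one of these origins. For $n=2$ the dimension is always $2d$ (see \cite{Fo}), as in the stratum computed at the end of \cite{Ro}. For $n\geq 3$ it depends on $J$ in a complicated way.

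Brian\c{c}on and Iarrobino \cite{BI} proved that $\dim \Hilb^d(\Af^n)$ has the order of magnitude of $d^{2-2/n}$. They also conjectured that, when $d=\binom{n+e-1}{n}$, the largest tangent space is the one at $\mm^e$, where $\mm=(X_1,\dots,X_n)$. The corresponding statements for the number of generators and for the Betti numbers were proved by Berman \cite{Be} and Valla \cite{Va}. However, the tangent space is not controlled by the Betti numbers of $I$, and Sturmfels \cite{St} showed that the natural extension of the conjecture to all $d$ fails for $8$ points in $\Af^3$. For $n=3$, Ramkumar and Sammartano \cite{RS} proved the conjecture up to a factor $4/3$, and Mackenzie and Rezaee \cite{MR} proved it in full. Other values of $d$ are studied in \cite{Re} and, for threefolds, in \cite{ReS}. As far as we know, the conjecture was open for all $n\geq 4$.

We prove it in every dimension and over fields of any characteristic. More precisely, if $n\geq 2$ and $\binom{n+e-1}{n}\leq d\leq\binom{n+e}{n}$ with $e\geq 1$, then
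\begin{equation}\label{intro}
\begin{split}
\dim_k T(I)\leq{}& \binom{n+e-1}{n-1}\binom{n+e-2}{n-1}\\
&+\left(d-\binom{n+e-1}{n}\right)\left(\binom{n+e}{n-1}-\binom{n+e-2}{n-1}\right).
\end{split}
\end{equation}
The first summand is $\dim_k T(\mm^e)$. For $n\geq 3$, equality holds exactly when $I$ is a power of a maximal ideal (Corollary \ref{BI}).

The tangent space is $\Ext^1_\PS(\PS/I,\PS/I)$, and our method treats all the extension groups together. We show that, among the modules having $r$ generators and the length of $(\PS/\mm^e)^r$, this module has the largest $\Ext^i(M,M)$ for every $i$ (Theorem \ref{main}). The case $i=2$ concerns the obstruction space, and the case $r>1$ concerns Quot schemes. It follows that the maximum of $\dim_k T(I)$ over $\Hilb^d(\Af^n)$ is asymptotic to $n^2(n!)^{-2/n}d^{2-2/n}$ (Corollary \ref{asym}). We do not determine the exact maximum when $d$ is not the colength of a power of $\mm$.

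The proofs in \cite{RS} and \cite{MR} cut a strongly stable ideal into ideals in two variables. Here we do not degenerate to a monomial ideal. Instead we fix a linear form $z$ and compare $M$ with $M/(0:_Mz)$. The main point is a filtration of the complex that computes $\Ext(M,M)$. It bounds the difference between the two modules by the length and the Betti numbers of the hyperplane section $M/zM$ (Theorem \ref{filtration} and Corollary \ref{step}).

For general $z$, these invariants satisfy two estimates of a classical kind. The first is a linear form of Green's hyperplane restriction theorem (\cite{Gr}; see \cite{Gre} for modules). The second is the bound on Betti numbers through annihilators of general linear forms (see \cite{CHH}). We prove the versions that we need in Section \ref{sec:general}. Finally, nothing is lost in these steps for the powers of $\mm$ (Theorem \ref{powers}), and a convexity argument completes the induction.

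\section{Notation}\label{sec:notation}

The field $k$ is algebraically closed, of any characteristic, and $\dim$ stands for $\dim_k$. We assume $n\geq 2$. Unless they are free modules or submodules of free modules, all modules have finite dimension over $k$. A module is \emph{local} if it is annihilated by a power of the ideal of the origin. We set
$$E_\PS(M,N)=\sum_i \dim\Ext^i_\PS(M,N)\,t^i,\qquad b_\PS(M)=E_\PS(M,k),$$
where $k=\PS/\mm$. The coefficients of $b_\PS(M)$ are the Betti numbers of $M$ at the origin. We use the same notation over polynomial rings in fewer variables.

For $F\in\mathbb{R}[t]$ we denote by $F_i$ the coefficient of $t^i$, and we put $\chi_i(F)=F_i-F_{i-1}+\dots+(-1)^iF_0$. We write
$$F\preceq G \quad\Longleftrightarrow\quad G-F=(1+t)H \hbox{ for some $H\in\mathbb{R}[t]$ with non-negative coefficients.}$$
In this case $H_i=\chi_i(G)-\chi_i(F)$. Hence $\chi_i(F)\leq\chi_i(G)$, and also $F_i\leq G_i$ because $F_i=\chi_i(F)+\chi_{i-1}(F)$. If $\deg F\leq n$ we set $F^*=t^nF(1/t)$. The operation $*$ preserves $\preceq$.

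Let $p(C)=\sum \dim H^i(C)\,t^i$ for a bounded complex $C$ in degrees $\geq 0$ with finite dimensional cohomology. For an exact sequence $0\to C'\to C\to C''\to 0$ with connecting maps $\delta_i$, we have $p(C')+p(C'')-p(C)=(1+t)\sum \operatorname{rank}(\delta_i)t^i$. Therefore
\begin{equation}\label{morse}
p(C)\preceq p(C')+p(C''),
\end{equation}
with equality if the connecting maps vanish. Applying this to a composition series of a local module $K$ we get
\begin{equation}\label{series}
E(L,K)\preceq \dim K\cdot E(L,k),\qquad E(K,L)\preceq\dim K\cdot E(k,L).
\end{equation}

The Koszul complex of the operators $X_i\otimes 1-1\otimes X_i$ on $\PS\otimes_k M$ is a free resolution of $M$. So $\Ext_\PS(M,N)$ is the cohomology of the Koszul complex of the commuting operators
$$D_i(f)=X_if-fX_i\qquad (i=1,\dots,n)$$
on $\Hom_k(M,N)$. In particular $E_\PS(k,k)=(1+t)^n$. Moreover $\Ext^i_\PS(k,M)\simeq\Tor^\PS_{n-i}(k,M)$, so that $E_\PS(k,M)=t^nb_\PS(M)(1/t)$.

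For integers $m\geq 0$ and $e\geq 1$, let $a_m(e)=\binom{m+e-1}{m}$. This is the number of monomials of degree less than $e$ in $m$ variables. We put $a_m(e)=0$ for $e\leq 0$, and we extend $a_m$ to a function on $\mathbb{R}$ which is affine between consecutive integers. All the $a_m$ are non-decreasing. For $m\geq 1$ the function $a_m$ is an increasing bijection of $[0,\infty)$, and
\begin{equation}\label{pascal}
a_m(x)-a_m(x-1)=a_{m-1}(x).
\end{equation}

Finally, let $M=\PS^r/U$ have dimension $d$. The tangent space to $\Quot^d(\PS^r)$ at this quotient is $\Hom_\PS(U,M)$. The exact sequence
$$0\to\Hom_\PS(M,M)\to M^r\to\Hom_\PS(U,M)\to\Ext^1_\PS(M,M)\to 0$$
gives
\begin{equation}\label{tangent}
\dim\Hom_\PS(U,M)=rd+\chi_1(E_\PS(M,M)).
\end{equation}
For $r=1$ it gives $T(I)\simeq\Ext^1_\PS(\PS/I,\PS/I)$. The usual obstruction space is $\Ext^1_\PS(U,M)\simeq\Ext^2_\PS(M,M)$.

\section{Extensions of $M$ and extensions of its hyperplane section}\label{sec:filtration}

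In this section $z$ is any non-zero linear form. After a change of coordinates we may assume that $z=X_1$, and we identify $\RR=\PS/(z)$ with $k[X_2,\dots,X_n]$.

\begin{defin}\label{pieces}
For a $\PS$-module $M$ we set
$$K=(0:_Mz),\qquad M'=M/K,\qquad \ov M=M/zM .$$
The modules $K$ and $\ov M$ are $\RR$-modules of the same dimension. Multiplication by $z$ induces an injective map $M'\to M$ with cokernel $\ov M$.
\end{defin}

\begin{theorem}\label{filtration}
The Koszul complex that computes $\Ext_\PS(M,M)$ has a filtration in three steps, whose successive quotients have as $i$-th cohomology
$$\Ext^i_\RR(\ov M,K),\qquad \Ext^i_\P{}(M',M'),\qquad \Ext^{i-1}_\RR(K,\ov M),$$
where the middle group is taken over $\PS$. Hence
$$E_\PS(M,M)\preceq E_\RR(\ov M,K)+E_\PS(M',M')+t\,E_\RR(K,\ov M).$$
\end{theorem}

\begin{proof}
Let $C$ be the complex $D_1\colon\End_k(M)\to\End_k(M)$, placed in degrees $0$ and $1$. The operators $D_2,\dots,D_n$ act on $C$, and $\Ext_\PS(M,M)$ is the cohomology of the total Koszul complex of $D_2,\dots,D_n$ on $C$. We define $F\subseteq G\subseteq C$ by
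\begin{align*}
F^0&=\{f : f(M)\subseteq K\}, & F^1&=\{g : g(M)\subseteq K,\ g(K)=0\},\\
G^0&=\{f : f(K)\subseteq K\}, & G^1&=\{g : g(K)=0\}.
\end{align*}
If $f\in G^0$, then both $zf$ and $fz$ vanish on $K$, so $D_1f\in G^1$. If $f\in F^0$, then $D_1f=-fz\in F^1$. Thus $F$ and $G$ are subcomplexes. They are stable under $D_2,\dots,D_n$ because $K$ is a submodule.

The complex $F$ is $\Hom_k(M,K)\to\Hom_k(M',K)$. Up to sign, its differential is composition with the injective map $M'\to M$ induced by $z$. So it is surjective, with kernel $\Hom_k(\ov M,K)$.

Both terms of $G/F$ are $\End_k(M')$, and the differential is the operator $D_1$ of the module $M'$.

The complex $C/G$ is $\Hom_k(K,M')\to\Hom_k(K,M)$. Since $fz$ vanishes on $K$, its differential is composition with the same map $M'\to M$. So it is injective, with cokernel $\Hom_k(K,\ov M)$.

All these identifications commute with $D_2,\dots,D_n$. Forming the total Koszul complex of these operators preserves exact sequences and quasi-isomorphisms. This proves the first assertion, and the second follows from \eqref{morse}.
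\end{proof}

\begin{cor}\label{step}
If $M$ is local, then
$$E_\PS(M,M)\preceq E_\PS(M',M')+\dim\ov M\cdot\bigl(b_\RR(\ov M)+b_\RR(\ov M)^*\bigr).$$
\end{cor}

\begin{proof}
Apply \eqref{series} to the first and the last term in Theorem \ref{filtration}. Then use $\dim K=\dim\ov M$ and $t\,E_\RR(k,\ov M)=t\cdot t^{n-1}b_\RR(\ov M)(1/t)=b_\RR(\ov M)^*$.
\end{proof}

For a cyclic module, the coefficient of $t$ in $b_\RR(\ov M)+b_\RR(\ov M)^*$ is the number of generators of the ideal of $\ov M$ in $\RR$ plus the dimension of the socle of $\ov M$. By iterating the corollary we can therefore bound $\dim T(J)$, for a monomial ideal $J$, by looking at the slices of its sous-escalier. The next examples show that the resulting bound can be exact, and that it depends strongly on $z$.

\begin{example}\label{es1}
Let $n=3$ and $X_1<X_2<X_3$, and consider the strongly stable ideal $J=(X_1^2,X_2,X_3)^2$, of colength $8$. We use $z=X_1$ four times. The first two sections are $\RR/(X_2,X_3)^2$, and the last two are $k$. So
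$$\dim T(J)\leq 3(3+2)+3(3+2)+(2+1)+(2+1)=36 .$$
This is the exact value. Indeed $J$ is the extension of $\mm^2$ along the flat map $X_1\mapsto X_1^2$, of degree $2$, and $\dim T(\mm^2)=18$.
\end{example}

\begin{example}\label{es2}
Let $n=3$ and $J=(X_1)+(X_2,X_3)^4$, of colength $10$. With $z=X_1$ we have $M'=0$, and the bound is $10(5+4)=90$. This is more than $\dim T(\mm^3)=60$. With $z=X_2$ the successive sections are curvilinear, of lengths $4,3,2,1$, and the bound is $30$.
\end{example}

\section{General hyperplane sections}\label{sec:general}

We now show that a general linear form avoids the loss seen in Example \ref{es2}. Since we argue by induction on the number of variables, in this section we work over $\mathcal{Q}=k[X_1,\dots,X_m]$ with $m\geq 1$.

\begin{lemma}\label{green}
Let $L$ be a local $\mathcal{Q}$-module generated by $r$ elements. There is a linear form $z\neq 0$ with the following properties.
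\begin{itemize}
\item[i)] If $\dim L\leq r\,a_m(x)$ with $x\geq 0$, then $\dim L/zL\leq r\,a_{m-1}(x)$.
\item[ii)] If $m\geq 2$ and both inequalities in i) are equalities for an integer $x=e\geq 1$, then $(X_1,\dots,X_m)^eL=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $G$ be the graded module associated to $L$ with respect to $(X_1,\dots,X_m)$. It is generated by $r$ elements of degree $0$, so $h_j:=\dim G_j\leq r\dim\mathcal{Q}_j$. Put $\lambda_0=1$ and $\lambda_j=(m-1)/(j+m-1)$ for $j\geq 1$. We claim that, for general $z$,
\begin{equation}\label{ratio}
\dim (G/zG)_j\leq\lambda_jh_j\qquad\hbox{for all } j .
\end{equation}
The condition is open and only finitely many $h_j$ are non-zero. So it is enough to find one suitable $z$ for each fixed $j\geq 1$.

Choose linear forms $\ell_1,\dots,\ell_{j+m-1}$, any $m$ of which are independent. Consider the products of $j$ distinct forms among them. There are $\dim\mathcal{Q}_j$ such products. Given one of them, the remaining $m-1$ forms vanish on a line. On this line all the other products vanish, while the given one does not. So the products are a basis of $\mathcal{Q}_j$.

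We can then choose a basis of $G_j$ in which every element is one of these products times one of the generators of $G$. Each basis element lies in $\ell_iG_{j-1}$ for at least $j$ values of $i$. Hence, for some $i$, at least $jh_j/(j+m-1)$ basis elements lie in $\ell_iG_{j-1}$. This proves \eqref{ratio}.

The graded module associated to $L/zL$ is a quotient of $G/zG$. Therefore $\dim L/zL\leq\sum\lambda_jh_j$. The sequence $\lambda_j$ is non-increasing. On the interval $[j,j+1]$, the slope of $a_m$ is $\dim\mathcal{Q}_j$ and the slope of $a_{m-1}$ is $\lambda_j\dim\mathcal{Q}_j$. Take an integer $e\geq 1$ with $e-1\leq x\leq e$, and put $\lambda=\lambda_{e-1}$. Then
\begin{align*}
\sum_j\lambda_jh_j&=\lambda\sum_jh_j+\sum_j(\lambda_j-\lambda)h_j
\ \leq\ \lambda r\,a_m(x)+r\sum_{j<e}(\lambda_j-\lambda)\dim\mathcal{Q}_j\\
&=r\,a_{m-1}(e)-\lambda r\bigl(a_m(e)-a_m(x)\bigr)=r\,a_{m-1}(x).
\end{align*}
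This gives i). If $m\geq 2$, then $\lambda_j<\lambda$ for all $j\geq e$. So equality forces $h_j=0$ for $j\geq e$, which gives ii).
\end{proof}

\begin{defin}\label{defB}
For $x\geq 0$ we set
$$B_m(x)=a_0(x)(1+t)+\sum_{j=1}^{m-1}a_j(x)\,t(1+t)^j\ \in\mathbb{R}[t].$$
\end{defin}

Let $e$ be a positive integer. By the Eliahou--Kervaire resolution \cite{EK}, $B_m(e)$ is the polynomial of the Betti numbers of $\mathcal{Q}/(X_1,\dots,X_m)^e$, and for $i\geq 1$ the $i$-th free module in the minimal resolution is generated in degree $e+i-1$.

\begin{lemma}\label{betti}
Let $L$ be a local $\mathcal{Q}$-module generated by $r$ elements. If $\dim L\leq r\,a_m(x)$, then $b_\mathcal{Q}(L)\preceq rB_m(x)$.
\end{lemma}

\begin{proof}
Take $z$ as in Lemma \ref{green}, and put $\ov L=L/zL$ and $K=(0:_Lz)$. Then $\dim K=\dim\ov L\leq r\,a_{m-1}(x)$. If $m=1$, the module $L$ is a direct sum of $\dim\ov L$ cyclic modules. So $b_\mathcal{Q}(L)=(1+t)\dim\ov L$, and the assertion follows.

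Let $m\geq 2$ and $\ov{\mathcal{Q}}=\mathcal{Q}/(z)$. The complex given by $z$ on $\Hom_k(L,k)$ has cohomology $\Hom_k(\ov L,k)$ in degree $0$ and $\Hom_k(K,k)$ in degree $1$. We form the Koszul complex of the other variables and use \eqref{morse}, \eqref{series} and induction on $m$:
\begin{align*}
b_\mathcal{Q}(L)&\preceq b_{\ov{\mathcal{Q}}}(\ov L)+t\,b_{\ov{\mathcal{Q}}}(K)\\
&\preceq rB_{m-1}(x)+r\,a_{m-1}(x)\,t(1+t)^{m-1}=rB_m(x).\qedhere
\end{align*}
\end{proof}

\section{The powers of the maximal ideal}\label{sec:powers}

We now define the function that bounds $E_\PS(M,M)$ and show that the powers of $\mm$ reach it.

\begin{defin}\label{defPhi}
For $x\geq 0$ we set
$$W(x)=B_{n-1}(x)+B_{n-1}(x)^*=\sum_{j=0}^{n-2}a_j(x)V_j,$$
where $V_0=(1+t)(1+t^{n-1})$ and $V_j=(t+t^{n-1-j})(1+t)^j$ for $j\geq 1$.

We denote by $\Phi\colon[0,\infty)\to\mathbb{R}[t]$ the continuous function such that $\Phi(0)=0$ and, for every integer $e\geq 1$, $\Phi$ is affine with slope $W(e)$ on $[a_n(e-1),a_n(e)]$. The coefficient of $t^i$ in $\Phi(y)$ is denoted by $\Phi_i(y)$.
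\end{defin}

Since $V_j\succeq 0$, the slopes $W(e)$ are non-decreasing with respect to $\preceq$. If $n\geq 3$, then $V_{n-2}=2t(1+t)^{n-2}$ and $a_{n-2}$ is strictly increasing on $[0,\infty)$. Hence
\begin{equation}\label{strict}
\chi_i(W(e-1))<\chi_i(W(e))\qquad\hbox{for } e\geq 1 \hbox{ and } 1\leq i\leq n-2 .
\end{equation}

\begin{theorem}\label{powers}
For every integer $e\geq 0$,
$$E_\PS(\PS/\mm^e,\PS/\mm^e)=\sum_{j=1}^ea_{n-1}(j)W(j)=\Phi(a_n(e)).$$
\end{theorem}

\begin{proof}
The second equality follows from \eqref{pascal}. For the first one we use the grading. Let us call a complex of graded vector spaces \emph{linear} if its cohomology $H^i$ is concentrated
\begin{itemize}
\item in degrees $\geq 0$ for $i=0$,
\item in degree $-i$ for $0<i<n$,
\item in degrees $\leq -n$ for $i=n$,
\end{itemize}
and vanishes for all other $i$. In an extension of two linear complexes the connecting maps vanish, because they preserve the degree and raise $i$ by one. So the extension is linear, and \eqref{morse} is an equality.

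We prove the formula by induction on $e$, together with the linearity of the complex that computes $\Ext_\PS(\PS/\mm^e,\PS/\mm^e)$. The case $e=0$ is trivial. For $M=\PS/\mm^e$ with $e\geq 1$ we have
$$M'=\PS/\mm^{e-1},\qquad \ov M=\RR/(X_2,\dots,X_n)^e,\qquad K\simeq k(1-e)^{a_{n-1}(e)}.$$
The filtration of Theorem \ref{filtration} is homogeneous, provided we twist the term $C^1$ by $(1)$. Its middle quotient is linear by the inductive hypothesis.

The first quotient has cohomology $\Ext^i_\RR(\ov M,K)$. This lies in degree $e-1$ for $i=0$, and in degree $(e-1)-(e+i-1)=-i$ for $1\leq i\leq n-1$.

The last quotient has cohomology $\Ext^{i-1}_\RR(K,\ov M)(1)$. Since $\Ext^{i-1}_\RR(k,\ov M)\simeq\Tor^\RR_{n-i}(k,\ov M)(n-1)$, this is a direct sum of copies of $\Tor^\RR_{n-i}(k,\ov M)(n+e-1)$. It lies in degree $(e+n-i-1)-(n+e-1)=-i$ for $1\leq i<n$, and in degree $-n-e+1$ for $i=n$.

So the three quotients are linear and their contributions add up. As $K$ is a direct sum of copies of $k$, the first and the last quotient together contribute exactly $a_{n-1}(e)W(e)$.
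\end{proof}

\begin{example}\label{es3}
For an integer $e\geq 1$, the constant term of $W(e)$ is $1$. Its coefficient of $t$ is
$$\sum_{j=0}^{n-2}a_j(e)+a_{n-2}(e)=a_{n-2}(e+1)+a_{n-2}(e)=a_{n-1}(e+1)-a_{n-1}(e-1).$$
Hence $\Phi_0(y)=y$. The sum in Theorem \ref{powers} telescopes to the known value $\dim T(\mm^e)=a_{n-1}(e)a_{n-1}(e+1)$, and $\Phi_1(d)$ is the right hand side of \eqref{intro}. For $n=5$ and $e=2$ the whole polynomial is
$$6+75t+185t^2+185t^3+75t^4+6t^5 .$$
\end{example}

The last ingredient is the convexity property that allows us to use Corollary \ref{step} in an induction.

\begin{lemma}\label{convex}
Let $x>0$, $s=a_{n-1}(x)$ and $y\geq a_n(x)$. Then
$$\Delta:=\Phi(y)-\Phi(y-s)-sW(x)\succeq 0 .$$
If $\chi_i(\Delta)=0$ for some $i$ with $1\leq i\leq n-2$, then $x$ is an integer and $y=a_n(x)$.
\end{lemma}

\begin{proof}
The slopes of $\Phi$ are non-decreasing, and $a_n(x)-s=a_n(x-1)$ by \eqref{pascal}. So
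$$\Phi(y)-\Phi(y-s)\succeq\Phi(a_n(x))-\Phi(a_n(x-1)).$$
Write $x=e-1+\theta$, with $e\geq 1$ an integer and $0<\theta\leq 1$. The right hand side is equal to
$$(1-\theta)\,a_{n-1}(e-1)W(e-1)+\theta\,a_{n-1}(e)W(e).$$
Both $a_{n-1}(x)$ and $W(x)$ are affine in $\theta$. Subtracting their product, we obtain
$$\Delta\succeq\theta(1-\theta)\bigl(a_{n-1}(e)-a_{n-1}(e-1)\bigr)\bigl(W(e)-W(e-1)\bigr)\succeq 0 .$$

Suppose that $\chi_i(\Delta)=0$ with $1\leq i\leq n-2$. By \eqref{strict} we get $\theta=1$, that is $x=e$. On $[y-s,y]$ the slope of $\Phi$ is everywhere $\succeq W(e)$. If $y>a_n(e)$, it is $\succeq W(e+1)$ on a subinterval of positive length, and \eqref{strict} gives $\chi_i(\Delta)>0$. Hence $y=a_n(e)$.
\end{proof}

\section{The most singular point}\label{sec:main}

We can now prove the main result. We denote by $\mm_p$ the ideal of a point $p$.

\begin{theorem}\label{main}
Let $M$ be a $\PS$-module of dimension $d>0$ generated by $r$ elements.
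\begin{itemize}
\item[1)] We have $E_\PS(M,M)\preceq r^2\,\Phi(d/r)$. In particular
$$\dim\Ext^i_\PS(M,M)\leq r^2\,\Phi_i(d/r)\qquad\hbox{for every } i .$$
\item[2)] Equality holds if $M\simeq(\PS/\mm_p^e)^r$.
\item[3)] Let $n\geq 3$. Suppose that the two polynomials in 1) have the same $\chi_i$ for some $1\leq i\leq n-2$, or the same coefficient of $t^i$ for some $1\leq i\leq n-1$. Then $M\simeq(\PS/\mm_p^e)^r$ for some $p$ and $e$.
\end{itemize}
\end{theorem}

\begin{proof}
Item 2) follows from Theorem \ref{powers}. In 3), equality of the coefficients of $t^i$ implies, by 1), equality of both $\chi_i$ and $\chi_{i-1}$. At least one of these two indices lies between $1$ and $n-2$. So it is enough to consider the first hypothesis of 3).

Assume first that $M$ is local. We argue by induction on $d$, the inequality being trivial for the zero module. Choose $z$ as in Lemma \ref{green}, and define $x>0$ by
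$$\dim\ov M=rs,\qquad s=a_{n-1}(x).$$
Put $y=d/r$, and write $y=a_n(x_0)$. Lemma \ref{green} i) gives $x\leq x_0$, that is $y\geq a_n(x)$.

The modules $\ov M$ and $M'$ are quotients of $M$, so they are generated by $r$ elements. By Lemma \ref{betti} we have $b_\RR(\ov M)\preceq rB_{n-1}(x)$. Moreover $\dim M'=r(y-s)<d$. Then Corollary \ref{step}, the inductive hypothesis and Lemma \ref{convex} give
\begin{align*}
E_\PS(M,M)&\preceq E_\PS(M',M')+r^2sW(x)\\
&\preceq r^2\bigl(\Phi(y-s)+sW(x)\bigr)\preceq r^2\,\Phi(y).
\end{align*}
This proves 1).

Under the hypothesis of 3), the two sides of the last inequality have the same $\chi_i$. By Lemma \ref{convex}, $x$ is an integer $e$ and $y=a_n(e)$. Thus $\dim M=r\,a_n(e)$ and $\dim\ov M=r\,a_{n-1}(e)$. Lemma \ref{green} ii) gives $\mm^eM=0$. So $M$ is a quotient of $(\PS/\mm^e)^r$, and the two modules have the same dimension. This proves 3).

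In general $M$ is the direct sum of its localizations $M_p$ at the points of its support. Each of them is generated by $r$ elements, and $E_\PS(M,M)=\sum_p E_\PS(M_p,M_p)$. After a translation, the local case applies to every $M_p$. Moreover
$$\Phi(y+y')-\Phi(y)-\Phi(y')=\int_0^{y'}\bigl(\Phi'(y+u)-\Phi'(u)\bigr)\,du\succeq 0,$$
where $\Phi'$ is the slope. This proves 1).

Under the hypothesis of 3), every $M_p$ reaches equality for $\chi_i$. So $\dim M_p/r=a_n(e_p)\geq 1$ by the local case. If $y,y'\geq 1$ and $0<u<1$, the integrand above is $\succeq W(2)-W(1)$, and by \eqref{strict} the integral has $\chi_i>0$. Hence the support of $M$ is a single point, and 3) follows.
\end{proof}

The case $r=1$ and $d=a_n(e)$ of the following statement contains the conjecture of Brian\c{c}on and Iarrobino.

\begin{cor}\label{BI}
Let $X$ be a smooth quasi-projective variety of dimension $n\geq 2$, let $\mathcal{E}$ be a vector bundle of rank $r$ on $X$, and let $d>0$. At every closed point $[\mathcal{E}/\mathcal{U}]$ of $\Quot^d(\mathcal{E})$ we have
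$$\dim\Hom(\mathcal{U},\mathcal{E}/\mathcal{U})\leq r^2\,\Phi_1(d/r).$$
Equality holds if $\mathcal{U}=\mm_p^e\mathcal{E}$ for some $p$ and $e$. If $n\geq 3$, it holds only in this case.

In particular, \eqref{intro} holds at every point of $\Hilb^d(X)$, and for $d=\binom{n+e-1}{n}$
$$\dim T(I)\leq\dim T(\mm^e)=\binom{n+e-1}{n-1}\binom{n+e-2}{n-1}.$$
\end{cor}

\begin{proof}
The tangent space is a direct sum over the points of the support, and each summand depends only on the completion at that point. So we may assume that $X=\Af^n$ and $\mathcal{E}=\PS^r$. Let $M$ be the quotient. By \eqref{tangent}, Theorem \ref{main} and Example \ref{es3}, the tangent space has dimension
$$rd+\chi_1(E_\PS(M,M))\leq rd+r^2\bigl(\Phi_1(d/r)-d/r\bigr)=r^2\,\Phi_1(d/r).$$
The assertions about equality are items 2) and 3) of Theorem \ref{main}. Indeed, if $M\simeq(\PS/\mm_p^e)^r$, then $\mathcal{U}$ contains $\mm_p^e\PS^r$ and has the same colength.
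\end{proof}

\begin{cor}\label{asym}
Fix $n\geq 3$ and $0<i<n$. As $d\to\infty$, the maximum of $\dim\Ext^i_\PS(\PS/I,\PS/I)$ over all the ideals $I$ of colength $d$ is
$$\binom{n-2}{i-1}\,\frac{n^2}{(n!)^{2/n}}\;d^{\,2-2/n}\,\bigl(1+O(d^{-1/n})\bigr).$$
\end{cor}

\begin{proof}
Let $a_n(e)\leq d<a_n(e+1)$. By Theorem \ref{main} the maximum is at most $\Phi_i(a_n(e+1))$. It is at least $\Phi_i(a_n(e))$, as we see by adding $d-a_n(e)$ reduced points to the scheme defined by $\mm^e$.

The coefficient of $t^i$ in $W(j)$ is $2\binom{n-2}{i-1}j^{n-2}/(n-2)!+O(j^{n-3})$. By Theorem \ref{powers}, both bounds are then
$$\binom{n-2}{i-1}\frac{e^{2n-2}}{((n-1)!)^2}\bigl(1+O(1/e)\bigr).$$
We conclude because $d=(e^n/n!)(1+O(1/e))$.
\end{proof}

\begin{remark}\label{strata}
The cases $i=1$ and $i=2$ of Theorem \ref{main} bound the tangent space and the obstruction space. So the completed local ring of $\Hilb^d(X)$ at any closed point can be presented with at most $\Phi_1(d)$ parameters and at most $\Phi_2(d)$ equations.

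This applies to the strata of \cite{Ro}. Assume that $k$ has characteristic $0$, and let $J\subset k[X_0,\dots,X_n]$ be a saturated strongly stable ideal defining a scheme of length $d$. By \cite{BLR}, the stratum $\BSt(J_{\geq d})$ is an open subscheme of $\Hilb^d(\PP^n)$. Its construction uses $d\bigl(\binom{n+d}{n}-d\bigr)$ variables, but formally locally $\Phi_1(d)$ of them are always enough. For $d=a_n(e)$ this number is needed at the origin of the stratum given by $J=(X_1,\dots,X_n)^e$.
\end{remark}

\begin{example}\label{es4}
For $n=2$ we have $\Phi(y)=y(1+t)^2$. So $\Phi_1(8)=16$, which is the dimension of the tangent space in the last example of \cite{Ro}. Every point of $\Hilb^d(\Af^2)$ reaches the bound, which shows that the hypothesis $n\geq 3$ is needed in Theorem \ref{main} 3).

For $n=4$, the largest tangent spaces on the Hilbert schemes of $5$, $15$ and $35$ points have dimensions $40$, $200$ and $700$. They occur only at the translates of $\mm^2$, $\mm^3$ and $\mm^4$.

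For $n=3$ and $d=8$, the bound \eqref{intro} is $46$, while the ideal of Example \ref{es1} has $\dim T(J)=36$. By Corollary \ref{BI}, when $n\geq 3$ the bound is never reached if $d$ is not of the form $a_n(e)$. For such $d$ we do not know a formula for the exact maximum.
\end{example}

\end{document}
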